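\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in,a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Square ice, alternating sign matrices,\\ and local statistics in the bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The six-vertex model with weights $a=b=1$ and $c\ge1$ is studied under arbitrary fixed boundary conditions. With domain wall boundary conditions it describes the $\mathsf x$-enumerations of alternating sign matrices (ASMs) for all $\mathsf x\ge1$, in particular for $\mathsf x=1,2,3$. We prove that every nonzero, non-extremal slope is carried by exactly one Gibbs state, and that this state is the local limit of the model under any boundary condition which is macroscopically close to a plane of that slope. Consequently, the entries of a large random ASM around a prescribed position converge in law to the Gibbs state selected by the gradient of the limit shape, wherever this gradient exists and is nonzero and non-extremal. Away from zero slope, this establishes the Cohn--Kenyon--Propp picture of local statistics for a family of non-determinantal models. The proof combines a conserved current of Yang--Baxter origin with monotonicity and a multiscale regularity argument.
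\end{abstract}

\section{Introduction}

The six-vertex model with domain wall boundary conditions (DWBC) goes back to Korepin \cite{K}, and its partition function is given by Izergin's determinant \cite{I}. Its configurations are in bijection with alternating sign matrices (ASMs), which is the basis of Kuperberg's proof of their enumeration \cite{Ku}. Colomo and Pronko \cite{CP1} used orthogonal polynomials to obtain the $1$-, $2$- and $3$-enumerations of ASMs together with their refinements, that is, together with the law of a boundary row. Formulae of this kind do not reach the entries in the interior of the matrix.

On the macroscopic scale much is now known. The arctic curve was predicted in \cite{CP2} and established for uniform ASMs in \cite{A1}. The limit shape of uniform ASMs is the subject of \cite{BO}; see \cite{B} for other weights. Fluctuations have been studied along the arctic curve \cite{L,Edge} and at its contact points \cite{GL}. There remains the question of what a large ASM looks like around a given entry of the disordered region.

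For domino tilings, Cohn, Kenyon and Propp \cite{CKP} conjectured that one sees the translation invariant Gibbs state whose slope is that of the limit shape. This is known for the Aztec diamond, that is, for the $2$-enumeration \cite{CEP,CJY}, and Aggarwal \cite{A2} proved it for lozenge tilings of general domains. These proofs use determinantal structure. For the ice point, Sheffield's theory \cite{Sh} gives uniqueness of the ergodic state of a given slope and describes statistics averaged over macroscopic regions. The finer results \cite{DKMO,DKLM} on the interacting model concern flat boundary conditions. We know of no earlier result on the law at a prescribed site of the disordered region for DWBC away from the free fermion point.

The purpose of this paper is to determine that law for $a=b=1$, $c\ge1$, at all nonzero non-extremal slopes, for DWBC as well as for any other boundary condition. There are four steps.
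\begin{enumerate}
\item The macroscopic slope persists down to the lattice scale. The descent through scales follows the general plan of \cite{A2}, but uses no formula for the surface tension and no smoothness of it.
\item A state of nonzero slope is delocalized, even if it is not translation invariant. This is an argument of Mermin--Wagner type \cite{M}, based on Sutherland's identity \cite{Su}.
\item Delocalization implies translation invariance. The reason is that a bounded change of the boundary heights has no more effect, in total variation, than a rigid shift (Lemma~\ref{tv}).
\item Two such states of equal slope coincide. Here, and in the first step, we use a quantitative form of Sheffield's cluster swapping \cite{Sh} and of the Burton--Keane argument \cite{BK}.
\end{enumerate}

Section 2 defines the model and states the main theorem. Section 3 states its consequence for ASMs. Section 4 treats the surface tension and carries out the first step. Section 5 contains the other three steps and completes the proofs. Section 6 discusses what is left open. Two technical statements are proved in the appendices.

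\section{Square ice with fixed boundary conditions}

We describe arrow configurations by height functions on the faces of the lattice. Faces are identified with the points of $\Z^2$ and called sites; the vertices of the model become the unit plaquettes. We write $|x|=|x_1|+|x_2|$, $\|x\|=\max(|x_1|,|x_2|)$, $B_r(x)=\{y\in\Z^2:\|y-x\|\le r\}$ and $B_r=B_r(0)$. Paths and clusters refer to nearest neighbours, while $*$-paths may also make diagonal steps. For a finite set $\Lambda$, the boundary $\partial\Lambda$ consists of the sites outside $\Lambda$ which are $*$-adjacent to it.

A \emph{height function} is a map $h:\Z^2\to\Z$ with $h(x)\equiv x_1+x_2 \pmod 2$ which changes by $\pm1$ between neighbours. Its increments are the arrows. A plaquette is of type $c$ if $h$ is constant on both of its diagonals. Throughout, $c\ge1$ is fixed, and
\begin{equation}
W_\Lambda(h)=c^{\#\{\text{plaquettes of type $c$ meeting }\Lambda\}},
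\qquad \Delta=1-c^2/2 .
\end{equation}
Given a height function $g$, let $Z_\Lambda(g)$ be the total weight of the height functions equal to $g$ off $\Lambda$, and let $P^g_\Lambda$ be the corresponding probability measure. Inside $\Lambda$ only the values of $g$ on $\partial\Lambda$ matter.

A \emph{Gibbs state} is a law on arrow configurations such that, for every finite $\Lambda$, the conditional law of $h$ given its values off $\Lambda$ is $P_\Lambda^h$; here $h$ is normalized at a site outside $\Lambda$. The state has \emph{slope} $s$ if $h(x)-h(0)=s\cdot x+o(|x|)$ almost surely. Slopes lie in $Q=[-1,1]^2$.

\begin{theorem}\label{main}
Let $c\ge1$ and $0<\|s\|<1$. There is exactly one Gibbs state $\mu_s$ of slope $s$, and it is translation invariant. If $R_k\to\infty$ and the height functions $g_k$ satisfy
\begin{equation}\label{flat}
\max_{x\in\partial B_{R_k}}|g_k(x)-s\cdot x|=o(R_k),
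\end{equation}
then the law of the arrows under $P^{g_k}_{B_{R_k}}$ converges weakly to $\mu_s$.
\end{theorem}

No rate is required in \eqref{flat}. The condition $s\ne0$ cannot be dropped in general: for $c>2$ there are distinct antiferroelectric states of slope zero \cite{GP}.

We close this Section with the consequences of monotonicity that we need. Below, $C$ and $\gamma$ denote large and small positive constants, which may depend on $c$ and $s$. The indicator that the plaquette with lower left corner $x$ is of type $c$ equals
\begin{equation}\label{diag}
1-\tfrac12|h(x+e_1+e_2)-h(x)|-\tfrac12|h(x+e_1)-h(x+e_2)| .
\end{equation}
Since $c\ge1$, it follows that $W(h)W(h')\le W(h\vee h')W(h\wedge h')$. By the four functions theorem \cite{AD}, the total weights of finite sets of configurations then satisfy $W(\mathcal A)W(\mathcal B)\le W(\mathcal A\vee\mathcal B)W(\mathcal A\wedge\mathcal B)$. In particular,
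\begin{equation}\label{lattice}
Z_\Lambda(g)Z_\Lambda(g')\le Z_\Lambda(g\vee g')Z_\Lambda(g\wedge g').
\end{equation}
Moreover, if $g\le g'$ on $\partial\Lambda$, then $P_\Lambda^{g'}$ stochastically dominates $P_\Lambda^g$, and the marginals $p$ of $P^g_\Lambda$ and $p'$ of $P_\Lambda^{g'}$ on any subset of $\Lambda$ satisfy
\begin{equation}\label{mlr}
p(f)\,p'(f')\le p(f\wedge f')\,p'(f\vee f').
\end{equation}

Fix a box $V\ni0$. For $\Lambda\supset V$ let $d_V$ be the total variation distance between laws of the heights on $V$, and put
\[
\tau_\Lambda(g)=d_V(P_\Lambda^g,P_\Lambda^{g+2}),\qquad
m_\Lambda(g)=\max_jP^g_\Lambda(h(0)=j).
\]

\begin{lemma}\label{tv}
If $g\le g'\le g+2k$ on $\partial\Lambda$, then $d_V(P_\Lambda^g,P_\Lambda^{g'})\le k\,\tau_\Lambda(g)$. Furthermore, $\tau_\Lambda(g)\le C_V\,m_\Lambda(g)$, and the law of $h(0)/2$ is log-concave.
\end{lemma}

\begin{proof}
Let $p,p'$ be the marginals on $V$. If $p'(f')>p(f')$ and $f\ge f'$, then \eqref{mlr} gives $p'(f)\ge p(f)$. Hence the distance equals $p'(A)-p(A)$, where $A$ is the smallest increasing event containing $\{p'>p\}$. By monotonicity this is at most $P_\Lambda^{g+2k}(A)-P_\Lambda^g(A)\le k\tau_\Lambda(g)$.

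With $g'=g+2$, inequality \eqref{mlr} says that $j\mapsto p(f+2j)$ is log-concave without internal zeros; this includes the case $V=\{0\}$. Such a sequence is unimodal. So $\tau_\Lambda(g)$ is the sum of $\max_jp(f+2j)\le m_\Lambda(g)$ over the finitely many arrow configurations on $V$.
\end{proof}

For even $n$ and $p\in Q\cap(2\Z/n)^2$, the \emph{torus measure} of slope $p$ is defined on the height functions with $h(x+ne_i)=h(x)+np_i$, modulo constants, using the weight of one period. The next estimate is the martingale bound of \cite{CEP}.

\begin{lemma}\label{conc}
Under any $P^g_\Lambda$ or any torus measure, $h(x)-h(y)$ deviates from its mean by $t$ or more with probability at most $2\exp(-t^2/8|x-y|)$.
\end{lemma}

\begin{proof}
The allowed functions, together with their shifts by even constants, form a set closed under $\vee$ and $\wedge$. Fix the constant by prescribing $h(y)$, and reveal the heights along a shortest path from $y$ to $x$. The two possible outcomes of a step give data $f\le f'\le f+2$ on the revealed sites. By the four functions theorem the corresponding conditional means of $h(x)$ differ by at most $2$. Azuma's inequality concludes the proof.
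\end{proof}

\section{Alternating sign matrices}

An ASM is a square matrix with entries $0,\pm1$ in which the nonzero entries of each row and column alternate in sign and sum to $1$. In the $\mathsf x$-enumeration a matrix has weight $\mathsf x^k$, where $k$ is the number of its entries $-1$. The formula
\begin{equation}
h(i,j)=i+j-2\sum_{i'\le i,\ j'\le j}A_{i'j'},\qquad 0\le i,j\le N,
\end{equation}
identifies $N\times N$ ASMs with height functions obeying DWBC. The plaquettes of type $c$ are the $N+2k$ nonzero entries. Thus the $\mathsf x$-enumeration is the model of Section 2 with $c=\sqrt{\mathsf x}$.

Call a Lipschitz function on a convex subset of $\R^2$ \emph{admissible} if its gradient lies in $Q$. Let $\sigma:Q\to\R$ be the surface tension, defined in Section 4.1. A \emph{limit shape} for DWBC is a minimizer $\mathfrak h$ of $\int\sigma(\nabla\mathfrak h)$ among the admissible functions on $[0,1]^2$ which equal $|x_1-x_2|$ on the boundary.

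\begin{theorem}\label{asm}
Let $\mathsf x\ge1$, and let $A$ be a random $N\times N$ ASM with the weights of the $\mathsf x$-enumeration. Suppose that $\mathfrak h$ is differentiable at $\zeta\in(0,1)^2$ and that $s=\nabla\mathfrak h(\zeta)$ satisfies $0<\|s\|<1$. Then, for every sequence of sites $v_N$ with $v_N/N\to\zeta$, the arrow configuration seen from $v_N$ converges in law to $\mu_s$. In particular, every finite block of entries of $A$ around $v_N$ has a limit law, which depends only on $\mathsf x$ and $s$.
\end{theorem}

The proof gives the same conclusion in any sequence of domains, at an interior point near which the rescaled height function converges in probability to a function differentiable there with gradient $s$.

\section{The surface tension and the local slope}

In this Section $\|s\|<1$ and $\delta_0=(1-\|s\|)/2$.

\subsection{Preliminaries}

We need the variational principle \cite{CKP,Sh,LT} with a power-law error, so we derive it. Let $\Lambda$ be an $n\times n$ box, $n\ge2$. It is shown in Appendix A that
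\begin{equation}\label{pert}
|\log Z_\Lambda(g)-\log Z_\Lambda(g')|\le Ckn\log n
\qquad\text{if }|g-g'|\le k\text{ on }\partial\Lambda .
\end{equation}

Next, let $G$ be a random boundary condition taking finitely many values. We claim that $\E\log Z_\Lambda(G)\le\log Z_\Lambda(g)$ for some $g$ with $|g-\E G|\le2$ on $\partial\Lambda$. By approximation, take $G$ uniform on a list $g_1,\dots,g_M$. If $g_i-g_j>2$ somewhere on $\partial\Lambda$, replace this pair by $(g_i-2)\vee g_j$ and $g_i\wedge(g_j+2)$. This preserves $\sum g_i$, does not decrease $\prod Z_\Lambda(g_i)$ by \eqref{lattice}, and strictly decreases $\sum_i\sum_{\partial\Lambda}g_i^2$. When the process stops, all the $g_i$ are within $2$ of their mean, which proves the claim.

For admissible $\varphi$, let $[\varphi](x)$ be the largest integer of parity $x_1+x_2$ not exceeding $\varphi(x)$. This is a height function. Put $\Lambda_n=\{1,\dots,n\}^2$ and $\sigma_n(p)=-n^{-2}\log Z_{\Lambda_n}([p\cdot x])$. These functions are uniformly bounded on $Q$. If $\E G$ is within $O(1)$ of an affine function of slope $p\in Q$ on $\partial\Lambda$, the two facts above give
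\begin{equation}\label{cell}
\E\log Z_\Lambda(G)\le-n^2\sigma_n(p)+Cn\log n .
\end{equation}
For deterministic $G$ there is equality up to the same error.

Now let $h$ have law $P^g_{\Lambda'}$, and extend $u=\E h$ to $\R^2$ by bilinear interpolation. Let $\Lambda\subset\Lambda'$ be a square box with side of order $R$, and $\Omega\subset\R^2$ the corresponding square. Admissible functions on $\Omega$ will be extended admissibly to $\R^2$. For admissible $\varphi$ and integer $\ell$ set
\[
\varphi_\ell(x)=\ell^{-2}\int_{[0,\ell]^2}\varphi(x+y)\,dy .
\]
The gradient of $\varphi_\ell$ is $C/\ell$-Lipschitz. For $n^2\le\ell\le R$ we claim that
\begin{align}
\E\log Z_\Lambda(h)&\le-\int_\Omega\sigma_n(\nabla u_\ell)+CR^2\frac{\log n}{n}+CR\ell,\label{upper}\\
\log Z_\Lambda(g')&\ge-\int_\Omega\sigma_n(\nabla\varphi_\ell)-CR^2\frac{\log n}{n}-C(k+\ell)R\log R,\label{lower}
\end{align}
the latter whenever $|g'-\varphi|\le k$ on $\partial\Lambda$.

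To prove \eqref{upper}, note that its left side is the conditional entropy of the heights in $\Lambda$ plus $\E\log W_\Lambda$. Cut $\Lambda$ by a grid of mesh $n+1$ into $n\times n$ cells. The sites outside complete cells contribute $O(R^2/n+Rn)$. Averaging over the position of the grid bounds the rest by
\[
(n+1)^{-2}\sum_x\E\log Z_{x+\Lambda_n}(h).
\]
At a total cost $O(R\ell)$, replace each term by its average over the translates by $\{0,\dots,\ell-1\}^2$. This mixture of translates of $h$ has mean $u_\ell+O(1)$, which on $x+\Lambda_n$ is within $O(1)$ of an affine function of slope $\nabla u_\ell(x)$. So \eqref{cell} gives \eqref{upper}. For \eqref{lower}, change the boundary values to $[\varphi_\ell]$ by \eqref{pert}, and keep only the configurations equal to $[\varphi_\ell]$ outside the cells.

Applying \eqref{cell} to $[p\cdot x]$ with random $p$ shows that $\sigma_n$ obeys Jensen's inequality up to $C\log n/n$. By \eqref{pert}, it changes by at most as much when $p$ changes by $1/n$. Hence \eqref{upper} and \eqref{lower}, for affine boundary values and $R\to\infty$, show that $\sigma=\lim\sigma_n$ exists and that $|\sigma_n-\sigma|\le C\log n/n$. The function $\sigma$ is convex and continuous on $Q$.

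Finally take $n=\lfloor\sqrt\ell\rfloor$. By Lemma~\ref{conc}, the expected oscillation of $h-u$ on $\partial\Lambda$ is $O(\sqrt{R\log R})$. Combining \eqref{upper}, \eqref{lower} with $g'=h$, and Jensen's inequality for $\varphi_\ell$, we obtain
\begin{equation}\label{almost}
\int_\Omega\sigma(\nabla u_\ell)\le\int_\Omega\sigma(\nabla\varphi)+CR^{9/5}
\end{equation}
for $R^{1/2}\le\ell\le R^{2/3}$ and every admissible $\varphi$ with $|\varphi-u|=O(R^{2/3})$ on $\partial\Omega$.

\subsection{Level lines of the difference of two samples}

Let $h,h'$ be height functions on $B_{N+1}$, and put $D=(h-h')/2$. This integer-valued function changes by at most $1$ between neighbours. An \emph{arm of level $j$} is a $*$-path in $B_{N+1}$ which starts on $\partial B_N$ and on which $D=j$. Inserting a site at each diagonal step \emph{thickens} it to a path on which $|D-j|\le1$.

\begin{lemma}\label{top}
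If $j_1+2\le j\le j_2-2$, every path in $B_{N+1}$ from an arm of level $j_1$ to an arm of level $j_2$ meets an arm of level $j$.
\end{lemma}

\begin{proof}
Let $A$ be the cluster of $\{D<j\}$ containing the first thickened arm, and $A'$ the cluster of $B_{N+1}\setminus A$ containing the second. Both $A'$ and its complement are connected and meet $\partial B_N$. The edges between them therefore form a minimal cut, dual to a simple path which ends on the boundary. Their endpoints in $A'$ form an arm of level $j$.
\end{proof}

Call $x$ \emph{$(r,\rho)$-crowded} if $B_\rho(x)\subset B_N$ and
\begin{itemize}
\item[(a)] on each of the four axis segments of length $\rho$ issuing from $x$ there are at least $6r$ edges along which both $h$ and $h'$ descend, moving away from $x$;
\item[(b)] $B_r(x)$ meets two arms whose levels differ by at least $60$.
\end{itemize}
Put $\Gamma(p,p')=\sigma(p)+\sigma(p')-2\sigma((p+p')/2)\ge0$.

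\begin{proposition}\label{crowd}
For each $N$ let $h,h'$ be independent, each distributed according to a mixture of the measures $P^g_{B_N}$. Suppose that, with probability tending to one, their boundary values are within $o(N)$ of affine functions of slopes $p$ and $p'$. If the expected fraction of $(r,\rho)$-crowded sites is at least $\theta>0$ for large $N$, then $\Gamma(p,p')\ge\theta^4e^{-C\rho^2}$.
\end{proposition}

\begin{proof}
Fix boundary values $g,g'$, within $o(N)$ of affine functions, for which the crowded fraction is at least $\theta/4$ with probability at least $\theta/4$. Adding a constant to $g$, assume $D\ge0$ on $\partial B_N$.

\emph{Folding.} Fix a level $j$ and condition on the unordered pairs $\{h(x),h'(x)+2j\}$. What remains is the sign of $D-j$, which may be chosen freely on each cluster of $\{D\ne j\}$. By \eqref{diag}, the weight $W(h)W(h')$ is that of a ferromagnetic Ising model for these signs, with couplings along diagonals. Add the Edwards--Sokal bonds \cite{ES}, and reverse the sign on all positive bond clusters that meet $\partial B_N$. On these clusters $(h,h')$ becomes $(h'+2j,h-2j)$ and $D$ becomes $2j-D$. For given initial boundary values this map is injective and preserves the weight of the configuration with bonds. It also preserves $h+h'$ and the unordered pair of increments on each edge.

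Perform this operation for $j=8m,8m-8,\dots,8$, starting with $m$ large. The final boundary values $\tilde g,\tilde g'$ are deterministic and within $8$ of $(g+g')/2$. The law of the final pair is bounded above by
\begin{equation}\label{fold}
\frac{Z(\tilde g)Z(\tilde g')}{Z(g)Z(g')}\;P^{\tilde g}_{B_N}\otimes P^{\tilde g'}_{B_N}.
\end{equation}

Call a site \emph{high} if $D>4$ and \emph{low} otherwise. Call $x$ \emph{bad} if (a) holds and $B_r(x)$ meets three distinct high clusters which reach the boundary. A crowded site is bad after folding. Indeed, (a) is preserved. By Lemma~\ref{top}, $B_r(x)$ initially meets arms of levels $j$, $j+16$, $j+32$ for some $j\equiv6\pmod{16}$. At each step a thickened arm of such a level is reflected either entirely or not at all, and it ends with values in $\{5,6,7\}$. Any path between two of the three arms meets an arm of initial level $\equiv2\pmod{16}$, and that arm ends at level $2$.

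\emph{Bad sites are rare.} Consider two independent samples in an $L\times L$ box containing $B_\rho(x)$, with arbitrary boundary values, and suppose that $x$ is bad for this box. Replace $h$ by $h\wedge\kappa$, where
\[
\kappa(y)=\min_{z\in B_r(x)}\bigl(h'(z)+8+|y-z|\bigr)\ \ge\ h'(y)+8 .
\]
Since $B_r(x)$ contains a low site, $D\le4+4r$ on it. Therefore $h(y)>\kappa(y)$ implies $h(y)-h(x)>|y-x|-12r$. By (a), the change is confined to $B_\rho(x)$.

The new low set is the union of the old one with
\[
S=B_r(x)\cup\{y:\ \kappa(y)=h'(y)+8<h(y)\}.
\]
The set $S$ is connected: if $y$ satisfies the displayed condition, so does every site of a shortest path from $y$ to a minimizing $z$. Thus, after the change, $B_\rho(x)$ contains a connected low set adjacent to three distinct high clusters which reach the boundary. Call such an $x$ \emph{branching}. Comparing weights and counting preimages, we find that $x$ is at most $e^{C\rho^2}$ times more likely to be bad than to be branching.

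Take $n$ branching sites with disjoint boxes $B_\rho$. Contract their low sets, and also the $n'=O(L)$ high clusters which reach the boundary. This gives a simple planar bipartite graph with at least $3n$ edges, so $3n\le2(n+n')$. Hence there are $O(\rho^2L)$ branching sites in all, and the expected number of bad sites is at most $e^{C\rho^2}L$.

Now cut $B_N$ by a grid into cells of side $L=\lceil e^{C'\rho^2}/\theta\rceil$, with $C'$ large. Under the product measure in \eqref{fold} the cells are independent given the grid. A bad site $x$ with $B_\rho(x)$ inside a cell is bad for that cell. By Hoeffding's inequality, the bad fraction reaches $\theta/4$ with probability at most $\exp(-\gamma\theta^2|B_N|/L^2)$. So the ratio in \eqref{fold} is at least $(\theta/4)\exp(\gamma\theta^2|B_N|/L^2)$. By \eqref{pert}, its logarithm is $\Gamma(p,p')|B_N|+o(N^2)$.
\end{proof}

Condition (a) is supplied by the following lemma.

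\begin{lemma}\label{desc}
Let $h,h'$ be independent, each sampled from a translation invariant Gibbs state or from a sufficiently large torus. Suppose that each ascends along $\ell$ consecutive edges, in any axis direction, with probability at most $Ce^{-\gamma\ell}$. For every $\eps>0$ there is $M=M(\eps,c,C,\gamma)$ such that, for all $r\ge1$, condition {\rm(a)} holds with $\rho=Mr$ with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
Let $e$ be an axis direction. Suppose that $h$ descends somewhere on each axis segment of length $\ell$ from $y$. Then $h\wedge(h(y)-1+|\cdot-y-e|)$ agrees with $h$ off $B_\ell(y)$ and descends from $y$ to $y+e$. Place boxes $B_\ell(y)$ with spacing $3\ell$ along the segment from $x$ in direction $e$. For large $\ell$, Markov's inequality shows that with probability at least $1-\eps/8$ the boundary values of half of these boxes allow a common descent. Given the exterior, the boxes are independent, and each such descent has probability at least $e^{-C\ell^2}$. Now take $M$ large.
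\end{proof}

\subsection{A modulus of strict convexity}

Qualitative strict convexity of the surface tension is the subject of \cite{Sh,LT}. We need a rate.

\begin{proposition}\label{convex}
If $\|p-s\|\le\delta_0$, $p'\in Q$, $0<t\le\delta_0/2$ and $\|p-p'\|\ge t$, then
\[
\Gamma(p,p')\ge\omega(t):=\exp(-C_0t^{-6}).
\]
\end{proposition}

\begin{proof}
By convexity, $\Gamma(p,\cdot)$ is nondecreasing along rays from $p$. So assume $\|p-p'\|=t$, say $|p_1-p_1'|=t$. Sample $h,h'$ from tori of side $4N$ with slopes tending to $p,p'$, and restrict them to $B_{N+1}$. By Lemma~\ref{conc} their boundary values are as required in Proposition~\ref{crowd}, and Lemma~\ref{desc} applies uniformly in $p,p'$.

Let $r=\lceil C_1t^{-3}\rceil$ with $C_1$ large. Let $n(x)$ be the number of levels having an arm which meets the $r$ sites $x,\dots,x+(r-1)e_1$. The two ends of a row are trivial arms, whose levels differ by $tN+o(N)$. By Lemma~\ref{top}, the average of $\E\,n(x)$ over $x$ is at least $tr/2-o(1)$.

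On the other hand $n(x)\le r$, and Lemma~\ref{conc} gives $n(x)\le tr$ except with probability $Cre^{-\gamma t^2r}\le1/r$. Hence $n(x)>60$ has average probability at least $1/3$, and it implies (b). Apply Lemma~\ref{desc} with $\eps=1/20$, and Proposition~\ref{crowd} with $\theta=1/4$ and $\rho=Mr$.
\end{proof}

\subsection{The slope at the lattice scale}

The following deterministic statement is proved in Appendix B. It plays the role that the regularity theory of \cite{DS} has in \cite{A2}.

\begin{lemma}\label{pde}
Let $\Omega$ be a square of half-side $R$ and $\varphi$ an admissible function. There is an admissible minimizer $\tilde u$ of $\int_\Omega\sigma(\nabla\tilde u)$ with boundary values $\varphi$ which has the following properties.
\begin{itemize}
\item[\rm(i)] For affine $f$, the maximum of $|\tilde u-f|$ is attained on $\partial\Omega$.
\item[\rm(ii)] Let $\delta,t>0$, $\delta+2t\le\delta_0$ and $0<r\le\gamma t^2\omega(t)R$. Suppose that $|\tilde u(x+re_i)-\tilde u(x)-rs_i|\le\delta r$ for $i=1,2$ whenever both points lie in $\Omega$. Then $\|\nabla\tilde u-s\|\le\delta+2t$ almost everywhere in the concentric square of half-side $R/2$.
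\end{itemize}
\end{lemma}

Call a law on arrow configurations \emph{$s$-regular} if for every $\delta>0$ there are $C_\delta,\gamma_\delta>0$ such that
\begin{equation}\label{regular}
\mathbb P\bigl(|h(x)-h(y)-s\cdot(x-y)|>\delta|x-y|\bigr)\le C_\delta e^{-\gamma_\delta|x-y|}
\qquad\text{for all }x,y .
\end{equation}
Such a law has slope $s$, by the Borel--Cantelli lemma.

\begin{proposition}\label{reg}
Under \eqref{flat}, every limit point of the laws of the arrows is an $s$-regular Gibbs state.
\end{proposition}

\begin{proof}
Limit points are Gibbs states because the interaction has finite range. Let $u=\E h$ and fix $\delta<\delta_0/10$. With a large integer $R$ associate
\[
R'=\lfloor R^{0.99}\rfloor,\qquad \ell(R)=\lfloor R^{2/3}\rfloor,\qquad
t(R)=(100\,C_0/\log R)^{1/6},
\]
so that $\omega(t(R))=R^{-0.01}$. Let $\Omega$ be a square of half-side $R$ in the domain, and let $\tilde u$ be given by Lemma~\ref{pde} with $\varphi=u_{\ell(R)}$. For $\ell\in\{\ell(R),\ell(R')\}$, use \eqref{almost} for both $u_\ell$ and $u_{\ell(R)}$, with the competitor $(\tilde u+u_\ell)/2$. Since $\tilde u$ is a minimizer, this gives $\int_\Omega\Gamma(\nabla\tilde u,\nabla u_\ell)\le CR^{1.8}$. By Proposition~\ref{convex}, outside a set of area $CR^{1.81}$,
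\begin{equation}\label{close}
\|\nabla\tilde u-\nabla u_\ell\|\le t(R)\quad\text{wherever either gradient is within $\delta_0$ of $s$.}
\end{equation}

Call $\Omega$ \emph{$\beta$-good} if $\|\nabla u_{\ell(R)}-s\|\le\beta$ on $\Omega$ outside a set of area $R^{1.9}$. Suppose this holds with $\beta\le5\delta$, and write $t=t(R)$. By \eqref{close}, $\|\nabla\tilde u-s\|\le\beta+t$ outside a set of area $2R^{1.9}$. Take $r=R^{0.97}$ and average $\partial_i\tilde u$ over rectangles of size $r\times tr/8$. This shows that the hypothesis of Lemma~\ref{pde}(ii) holds with $\beta+2t$ in place of $\delta$. That lemma, and \eqref{close} with $\ell=\ell(R')$, show that the concentric square of half-side $R'$ is $(\beta+5t)$-good, since $CR^{1.81}\le(R')^{1.9}$.

To start the iteration, let $\Omega$ be the whole box, so $R=R_k$. By \eqref{flat} and Lemma~\ref{pde}(i), $\tilde u=s\cdot x+o(R)$. For large $k$, part (ii) applies with $t=\delta$ and $r=\gamma\delta^2\omega(\delta)R$. With \eqref{close}, it shows that every square of half-side $R_k'$ centred in $B_{R_k/4}$ is $4\delta$-good.

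Iterate $R\mapsto R'$ until a scale $R\in[R_*,R_*^2]$ is reached, where $R_*=R_*(\delta)$ is large. Since $\log R$ decreases geometrically, the losses $5t$ add up to at most $C(\log R_*)^{-1/6}\le\delta$. So all squares of this last scale centred at points $z\in B_{R_k/4}$ are $5\delta$-good. Averaging over rectangles again, and using $|u-u_\ell|\le2\ell$, we get $|u(z+Re_i)-u(z)-Rs_i|\le7\delta R$. Therefore
\[
|u(x)-u(y)-s\cdot(x-y)|\le7\delta|x-y|+4R_*^2,\qquad x,y\in B_{R_k/4}.
\]
Since $\delta$ is arbitrary, Lemma~\ref{conc} gives \eqref{regular} in the limit.
\end{proof}

\section{The conserved current and the Gibbs states}

From now on $0<\|s\|<1$. The weights are invariant under $h\mapsto-h$ and under the reflections of the lattice, so we may assume $s_1>0$.

\subsection{Preliminaries}

Call a site $z$ \emph{free} if $h(z+e_2)=h(z-e_2)$, and then put $\eta(z)=h(z)-h(z+e_2)=\pm1$. Put $\eta(z)=0$ at the other sites. Thus $\eta(z)=-1$ means that $z$ is a local minimum of its column. Define also
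\[
\epsilon(z)=\begin{cases}
c^2/2&\text{if }h(z)\ne h(z+e_1+e_2),\\
-c^2/2&\text{if }h(z+e_1)\ne h(z+e_2),\\
0&\text{otherwise.}
\end{cases}
\]

Fix all heights except those on a finite segment of one row, whose sites we denote by $z_i=z_0+ie_1$. A free site has two possible heights, and any other site has one. The weight is a product of matrices $M_i$, whose entries are the weights of the two plaquettes containing $z_i$ and $z_{i+1}$. Let $\dot M_i$ be obtained from $M_i$ by multiplying each entry by $\epsilon(z_i)-\epsilon(z_i-e_2)$. Let $K_i=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ at a free site and $K_i=\Delta$ otherwise. Then
\begin{equation}\label{suth}
\dot M_i=K_iM_i-M_iK_{i+1}.
\end{equation}
This is Sutherland's identity \cite{Su}, the derivative of the Yang--Baxter equation. Up to $h\mapsto-h$ there are four cases to check. With the states ordered as $\eta=+1,-1$, they are
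\[
\begin{array}{lll}
\text{both sites free, adjacent rows ascending:}&
M=\left(\begin{smallmatrix}1&c^2\\0&1\end{smallmatrix}\right),&
\dot M=\left(\begin{smallmatrix}-c^2&0\\0&c^2\end{smallmatrix}\right);\\[3pt]
\text{only $z_i$ free:}&M=(c,c)^T,&\dot M=\tfrac12c^2M;\\[3pt]
\text{only $z_{i+1}$ free:}&M=(c,c),&\dot M=-\tfrac12c^2M;\\[3pt]
\text{neither site free:}&M=1,&\dot M=0.
\end{array}
\]

We now represent the insertion of $K_i$ by a random variable. This uses flips of straight strings of sites, similar to those in the dynamics of \cite{BB}. Let $t_k,m_k,d_k$ be the increments of $h$ over $k$ steps to the right from $z+e_2$, $z$, $z-e_2$, respectively. If $\eta(z)=-1$, put
\begin{equation}\label{J}
J(z)=\sum_{k\ge0}\mathbf 1[\,t_k=d_k=k,\ m_{k+1}=k+1\,]\;c^{\,t_{k+1}+d_{k+1}-2k}.
\end{equation}
If $\eta(z)=1$, apply this formula to $-h$. If $\eta(z)=0$, put $J(z)=\Delta$. Let $\lambda(z)$ be the largest $k$ with $|t_k|=k$. It does not depend on the row of $z$, and $|J(z)|\le C(1+\lambda(z))$.

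Suppose that $z_i,\dots,z_{i+\lambda(z_i)}$ lie in the segment, and that $F$ does not depend on the heights at $z_{i+1},\dots,z_{i+\lambda(z_i)}$. With brackets denoting the conditional expectation on the segment, we have
\begin{equation}\label{insert}
\langle J(z_i)F\rangle=\langle FK_i\rangle .
\end{equation}
On the right, $K_i$ is inserted between $M_{i-1}$ and $M_i$, and $F$ reads the height of $z_i$ on the left of $K_i$.

Indeed, this is trivial if $z_i$ is not free. Otherwise, by symmetry, consider a term with $\eta=-1$ on the left of $K_i$ and $\eta=+1$ on the right. Let $z_i,\dots,z_{i+k}$ be the maximal string along which the heights on the right ascend. Both adjacent rows must ascend along it. Lowering the string by $2$ gives an ordinary configuration which satisfies the $k$-th condition in \eqref{J}, and this correspondence is bijective. Only the two plaquettes containing $z_{i+k}$ and $z_{i+k+1}$ change weight, by the factor shown in \eqref{J}.

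\subsection{Delocalization}

\begin{proposition}\label{deloc}
There is no law on height functions with $\E h(0)^2<\infty$ whose conditional law on each finite $\Lambda$ is $P^h_\Lambda$ and whose arrows are $s$-regular.
\end{proposition}

\begin{proof}
Suppose that such a law exists. By \eqref{regular}, $\lambda(z)$ has exponential tails, uniformly in $z$. So $J(z)$ has uniformly bounded moments, and it is within $Ce^{-\gamma k}$ in $L^2$ of a function of the arrows in $B_k(z)$.

\emph{Step 1: a Mermin--Wagner argument.} Consider the lattice divergence
\[
\xi(z)=\epsilon(z)-\epsilon(z-e_2)+J(z+e_1)-J(z).
\]
Condition on all heights except those at $z,\dots,z+ke_1$. If $\lambda(z)$ and $\lambda(z+e_1)$ are less than $k$, then $\langle\xi(z)\rangle=0$ by \eqref{suth} and \eqref{insert}. Hence, for any $F$ which does not depend on these heights,
\begin{equation}\label{decay}
|\E\,\xi(z)F|\le Ce^{-\gamma k}\|F\|_{L^2}.
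\end{equation}
It follows that $G(z,z')=\E\,\xi(z)\xi(z')$ is $O(e^{-\gamma|z-z'|})$. Moreover $\sum_{z'}G(z,z')=0$: the sum of $\xi$ over $B_n$ consists of $O(n)$ terms $\epsilon$ and $J$ at the boundary of $B_n$, to which \eqref{decay} applies. For finitely supported $\chi$ we obtain
\[
\E\Bigl(\sum_z\chi(z)\xi(z)\Bigr)^2
=-\frac12\sum_{z,z'}\bigl(\chi(z)-\chi(z')\bigr)^2G(z,z')
\le C\sum_{|z-z'|=1}\bigl(\chi(z)-\chi(z')\bigr)^2 .
\]
In two dimensions the right side can be made to tend to $0$ while $0\le\chi\le1$ and $\chi\to1$ pointwise. By the Cauchy--Schwarz inequality, for every site $v$,
\[
\sum_z\E\,\xi(z)h(v)=0 .
\]
By \eqref{decay} this series converges absolutely, and only the row of $v$ contributes.

Put $z_i=v+ie_1$, sum over $-n\le i<n$, and condition on the exterior of the segment $|i|\le2n$. Outside an event of exponentially small probability, \eqref{insert} applies at $z_{\pm n}$. By \eqref{suth} the terms with $\dot M_i$ telescope, separately for $i<0$ and for $i\ge0$. The insertions of $K_{\pm n}$ cancel against $J(z_{\pm n})$. What remains is
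\[
\langle h(v)K_0-K_0h(v)\rangle=2\langle\eta(v)J(v)\rangle .
\]
Letting $n\to\infty$ gives $\E\,\eta(v)J(v)=0$.

Let $J^*$ be defined as $J$, with steps to the left. By \eqref{insert} and its mirror image, $\E[J(v);\eta(v)=1]=\E[J^*(v);\eta(v)=-1]$, since both represent the insertion with $\eta=+1$ on the left and $\eta=-1$ on the right. Thus
\begin{equation}\label{speed}
\E\bigl[J(v)-J^*(v);\ \eta(v)=-1\bigr]=0\qquad\text{for all }v.
\end{equation}

Average the law of the arrows over translations in growing boxes, and take a limit point. It is a translation invariant $s$-regular Gibbs state, and it satisfies \eqref{speed} by the uniform local approximation of $J$ and $J^*$. For the rest of the proof we work with this state, normalized by $h(0)=0$.

\emph{Step 2: reflection.} Put $h^*(x_1,x_2)=h(-x_1,x_2)$. Call a row \emph{ordered} if $h\ge h^*$ on its right half. Since $s_1>0$, almost surely there is $k$ with $h(je_1)\ge0\ge h(-je_1)$ for all $j\ge2k$. Then row $0$ is ordered for the height function
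\[
\bigl(h\vee(k-|x-ke_1|)\bigr)\wedge\bigl(|x+ke_1|-k\bigr),
\]
which differs from $h$ at finitely many sites because $\|s\|<1$. By the Gibbs property, every tail event of positive probability is therefore compatible, with positive probability, with row $0$ being ordered. Apply this to the event that only finitely many rows above (or below) row $0$ are ordered. By Poincar\'e recurrence it is almost surely incompatible with row $0$ being ordered, so it is null.

Let $U_n$ be the largest subset of $B_n\cap\{x_1>0\}$ with $h\ge h^*$ on $\partial U_n$. Long rectangles between ordered rows have this property, so $U_n$ increases to the half-plane $\{x_1>0\}$. The event $\{U_n=U\}$ is determined by the heights outside $U$ and its mirror image. Condition on $U_n$ and on these heights. Then $h$ and $h^*$ have the laws $P^h_{U_n}$ and $P^{h^*}_{U_n}$ on $U_n$, and the first dominates the second. Letting $n\to\infty$, we see that, given the heights on the axis $x_1=0$, the law of $h$ on the right half-plane dominates that of $h^*$.

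Given the axis, every term of \eqref{J} is an increasing function of the heights on the right. The term $k=0$ remains increasing after subtracting $c^{-2}\mathbf 1[m_1=1]$. So \eqref{speed} forces
\begin{equation}\label{equal}
\E\bigl[h(e_1)-h^*(e_1);\ \eta(0)=-1\bigr]=0 .
\end{equation}

\emph{Step 3: propagation along the axis.} Let $k\in\Z$. Let $A$ be an event, determined by the axis, on which $\eta(0)=-1$ and $h$ ascends along the axis from $0$ to $ke_2$. Let $p_n$ and $p_n^*$ be the marginals of $P^h_{U_n}$ and $P^{h^*}_{U_n}$ on the sites from $e_1$ to $e_1+ke_2$, on the event that $U_n$ contains these sites. The lowest configuration $f_0$ on them occurs exactly when the height at $e_1$ is $-1$. By \eqref{mlr}, $p_n^*(f)p_n(f_0)\le p_n^*(f_0)p_n(f)$ for all $f$. Hence
\[
p_n^*(f_0)\,d_{\rm TV}(p_n,p_n^*)\le p_n^*(f_0)-p_n(f_0).
\]
By \eqref{equal}, the right side tends to $0$ in probability on $A$.

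On the other hand, $h^*\wedge(|x-e_1|-1)$ realizes $f_0$ and differs from $h^*$ only at finitely many sites, all with $x_1>0$. Let $A_m$ be the event that these sites lie in $B_m$. When $U_n\supset B_m\cap\{x_1>0\}$, the number $p_n^*(f_0)$ is at least $e^{-Cm^2}$ times the conditional probability of $A_m$. Since $\mathbb P(A_m)\to1$, it stays away from $0$ in probability. We conclude that
\[
\E\bigl[h(e_1+ke_2)-h^*(e_1+ke_2);\ A\bigr]=0 .
\]

From any site of the axis, going downhill along the axis almost surely leads to a local minimum; if both directions are downhill, choose $-e_2$. Sum over the position of this minimum and use translation invariance. The result is $\E[h(e_1)-h(-e_1)]=0$. But this expectation equals $2s_1>0$.
\end{proof}

\subsection{Translation invariance and uniqueness}

\begin{proposition}\label{inv}
If $\mu$ is an $s$-regular Gibbs state, then $\E_\mu\tau_{B_n}(h)\to0$ for every $V$, and $\mu$ is translation invariant.
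\end{proposition}

\begin{proof}
Suppose that the first statement fails. By Lemma~\ref{tv} there is $\eps>0$ such that $m_{B_n}(h)\ge\eps$ with probability at least $\eps$, for infinitely many $n$. Condition on this event, which depends only on the exterior of $B_n$. Normalize the heights so that the smallest conditional mode of $h(0)$ is $0$. By log-concavity, $\E h(0)^2$ is bounded in terms of $\eps$. The bound \eqref{regular} holds with $C_\delta/\eps$. A limit point of these laws contradicts Proposition~\ref{deloc}.

Now let $h'(x)=h(x+e_i)+1$, so that $h\le h'\le h+2$. The arrows of $h$ in $V$ have the law induced by $\E_\mu P^h_{B_n}$, and those of $h'$ have the law induced by $\E_\mu P_{B_n}^{h'}$. By Lemma~\ref{tv} the distance between these laws is at most $\E_\mu\tau_{B_n}(h)$, which tends to $0$.
\end{proof}

\begin{proposition}\label{uniq}
Any two $s$-regular Gibbs states $\mu,\mu'$ coincide.
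\end{proposition}

\begin{proof}
Both are translation invariant. Sample $h,h'$ from them independently. Suppose that, with positive probability, $D$ is constant on each of two infinite $*$-paths, with values differing by at least $60$. Then for some $r$ condition (b) holds with probability at least $2\theta>0$, for all $x$ and $N$. Lemma~\ref{desc} with $\eps=\theta$ and Proposition~\ref{crowd} give $\Gamma(s,s)>0$, which is absurd. Hence, for fixed $r$, the probability of (b) at $x=0$ tends to $0$ as $N\to\infty$.

Let $S$ be the union of the arms which avoid $B_r$, and let $S^+$ consist of $S$ and its $*$-neighbours. Let $U$ be the $*$-component of $B_N\setminus S^+$ containing $B_{r-1}$. The event that $S$ is a given set is determined by $D$ on the corresponding $S^+$. So, given $S$ and the heights off $U$, the pair has the law $P_U^h\otimes P_U^{h'}$.

If (b) fails at $0$, the oscillation of $D$ on $\partial U$ is at most $80$. To see this, take $y_1,y_2\in\partial U$ and $*$-neighbours $z_1,z_2\in S$ of them. Thicken a $*$-path which goes from $z_1$ to $z_2$ through $y_1$, $U$ and $y_2$. Only its first two and last two sites can lie in $S$. By Lemma~\ref{top}, every level between $D(z_1)$ and $D(z_2)$, at distance at least $2$ from both, has an arm meeting this path outside $S$. Such an arm must visit $B_r$. Thus $|D(z_1)-D(z_2)|<64$, and $|D(y_i)-D(z_i)|\le2$ gives the claim.

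On the event that the oscillation is at most $80$, apply Lemma~\ref{tv} in $U$, after adding a constant to $h'$. By convexity of the total variation distance, $\tau_U(h)$ is at most the conditional mean of $\tau_{B_{r-1}}(h)$. Letting $N\to\infty$, we find that the laws of the arrows in $V$ under $\mu$ and $\mu'$ are at distance at most $80\,\E_\mu\tau_{B_{r-1}}(h)$. This tends to $0$ as $r\to\infty$.
\end{proof}

\subsection{The local statistics}

\begin{proof}[Proof of Theorem~\ref{main}]
Boundary conditions satisfying \eqref{flat} exist, for example $[s\cdot x]$, and the space of arrow configurations is compact. By Propositions \ref{reg}, \ref{inv} and \ref{uniq}, all limit points of all such sequences are one and the same translation invariant Gibbs state $\mu_s$ of slope $s$. If $\mu$ is any Gibbs state of slope $s$, then $\mu$-almost every $h$ satisfies \eqref{flat} on the boxes $B_n$. Hence the arrows under $P^h_{B_n}$ converge in law to $\mu_s$, and averaging over $h$ gives $\mu=\mu_s$.
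\end{proof}

\begin{proof}[Proof of Theorem~\ref{asm}]
Let $u=\E h$. By \eqref{almost} and weak lower semicontinuity, every uniform limit point of $N^{-1}u(N\,\cdot)$ is a minimizer.

All minimizers have the same gradient near $\zeta$. Indeed, apply Lemma~\ref{pde} with $\varphi=\mathfrak h$ on a small square centred at $\zeta$. By differentiability, parts (i) and (ii) give $\|\nabla\tilde u-s\|\le\delta_0$ near $\zeta$. Since $\Gamma$ vanishes almost everywhere on the gradients of two minimizers, Proposition~\ref{convex} shows that $\nabla\mathfrak h=\nabla\tilde u$ there. For the same reason, any other minimizer on $[0,1]^2$ has this gradient near $\zeta$.

By Lemma~\ref{conc}, $N^{-1}(h(N\,\cdot)-h(v_N))$ therefore converges to $\mathfrak h-\mathfrak h(\zeta)$ uniformly near $\zeta$, in probability. Choose $R_N$ with $R_N/N\to0$ slowly enough. With probability tending to one, the heights on $\partial B_{R_N}(v_N)$ then satisfy \eqref{flat}, after recentring and subtracting a constant. Condition on these heights and apply Theorem~\ref{main}.
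\end{proof}

\section{Conclusion}

We have shown that, at a nonzero non-extremal slope, the bulk of the six-vertex model with $a=b\le c$ retains no information about the boundary except the slope. In particular, the local correlation functions of $1$-, $2$- and $3$-enumerated ASMs are asymptotically those of a translation invariant state. Integrability entered only through the local identity \eqref{suth}.

Zero slope, which by symmetry is the slope expected at the centre of the matrix, is not covered. There Theorem~\ref{main} is false for $c>2$, and we expect it to be true for $1\le c\le2$. The hypothesis $s\neq0$ was used only in Proposition~\ref{deloc}, so extending that statement would settle the case. Our method does not apply to $c<1$, where monotonicity fails, and the reflection argument requires $a=b$. Finally, we have characterized $\mu_s$ but have not computed its correlation functions in closed form.

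\appendix
\section*{Appendix A}

We prove \eqref{pert} for $\Lambda=\Lambda_n$. One passes from $g$ to $g'$ by lowering to $g\wedge g'$ and then raising. By the symmetry $h\mapsto-h$, it suffices to show that $Z_\Lambda(g)\le e^{Ckn\log n}Z_\Lambda(g')$ when $g-k\le g'\le g$ on $\partial\Lambda$.

Let $\kappa(x)=g'(0,x_2)+x_1$. This is a height function which dominates $g'$ on $\Lambda\cup\partial\Lambda$ and equals $g'$ on the left side. Along each row, $h-\kappa$ starts from a value at most $k$ and drops by $2$ at every descent of $h$. The map $h\mapsto h\wedge\kappa$ therefore changes at most $k/2$ horizontal increments in each row, and it is at most $(n+2)^{k(n+2)}$-to-one. A plaquette is of type $c$ exactly when its two horizontal increments differ, so the weight changes by a factor $c^{O(kn)}$. Applying the analogous map for each of the four sides turns the boundary values into $g'$.

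\section*{Appendix B}
\renewcommand{\theequation}{B.\arabic{equation}}
\setcounter{equation}{0}

Here we prove Lemma~\ref{pde}.

\emph{Approximation.} Let $\sigma^k$ be obtained from $\min_{p'\in Q}(\sigma(p')+k|p-p'|_2^2)$ by mollifying at scale $k^{-2}$ and adding $|p|_2^2/k$. These functions are smooth and uniformly convex with bounded Hessian. They converge to $\sigma$ uniformly on $Q$, and $\sigma^k(p)\ge k\operatorname{dist}(p,Q)^2-C$. Let $v_k$ minimize $\int_\Omega\sigma^k(\nabla v)$ with boundary values $\varphi$. It is smooth inside $\Omega$, and its difference with any affine function obeys the maximum principle \cite{GT}. The $v_k$ are bounded in $H^1$, hence locally equicontinuous by the Courant--Lebesgue lemma. A subsequence converges, weakly in $H^1$ and locally uniformly, to an admissible function $\tilde u$. By lower semicontinuity $\tilde u$ is a minimizer, and it satisfies (i).

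For (ii), write $v=v_k$ with $k$ large. On the concentric square of half-side $3R/4$ we have
\begin{equation}\label{coarse}
|v(x+re_i)-v(x)-rs_i|\le(\delta+t/2)r,\qquad |v(x)-v(y)|\le|x-y|+r .
\end{equation}
It suffices to show that $\|\nabla v-s\|<\delta+2t$ on the square of half-side $R/2$. With the origin at its centre, the function $v-s\cdot x+(\delta+t)\sum_i(x_i^2+r^2)^{1/2}$ has an interior minimum there, at which $\|\nabla v-s\|\le\delta+t$. So if the claim fails, there is a point of this square where $A=\nabla v$ satisfies $\|A-s\|=\delta+2t$. Move the origin to that point. Relabelling and reversing the axes if necessary, assume $A_1=s_1-\delta-2t$. Put
\[
w=v-v(0)-A\cdot x,\qquad F=\nabla\sigma^k(\nabla v)-\nabla\sigma^k(A).
\]
Then $\operatorname{div}F=0$, $F\cdot\nabla w\ge0$, and
\begin{equation}\label{rise}
w(x+re_1)-w(x)\ge\tfrac32tr,\qquad|w(x)-w(y)|\le2|x-y|+r .
\end{equation}
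The convex function $\sigma^k(p)-\sigma^k(A)-\nabla\sigma^k(A)\cdot(p-A)$ vanishes at $A$. By Proposition~\ref{convex} it is at least $\omega(t)/2$ when $\|p-A\|=t$, for large $k$. At $p=\nabla v$ it is a lower bound for $F\cdot\nabla w$. Hence
\begin{equation}\label{coercive}
F\cdot\nabla w\ge\frac{\omega(t)}{2t}\|\nabla w\|\qquad\text{where }\|\nabla w\|\ge t .
\end{equation}

\emph{A bound on the flux.} Let $L=tR/32$ and $\Pi=[-R/8,R/8]\times[-L,L]$. We claim that $\int|F|\le Cr^2$ over the square of side $r$ centred at any $y\in\Pi$. Take
\[
\kappa(x)=v(y)+s\cdot(x-y)+C_2r-\tfrac32\delta_0|x-y| .
\]
By \eqref{coarse}, for large $C_2$ we have $\kappa>v$ on that square and $\kappa<v$ on the boundary of a concentric square of side $Cr$. Test the equation in the larger square with $(\kappa-v)_+$. This gives $\int_{\kappa>v}q\cdot(\nabla v-\nabla\kappa)=0$, where $q=\nabla\sigma^k(\nabla v)$. Since $\|\nabla\kappa\|\le1-\delta_0/2$, convexity gives $q\cdot(\nabla v-\nabla\kappa)\ge\delta_0|q|/2-C$. As $\nabla\sigma^k(A)$ is bounded, the claim follows.

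Put $H=10r$. By \eqref{rise}, for $|x_2|\le L$ the function $w(\cdot,x_2)$ has a zero $X(x_2)$. For a suitable $C$, the tube
\[
T=\{x\in\Pi:\ |x_1-X(x_2)|\le Cr/t\}
\]
avoids the vertical sides of $\Pi$, with $w>H$ to its right and $w<-H$ to its left. Also $X$ changes by $O(r/t)$ when $x_2$ changes by at most $r$. So $T$ is covered by $O(L/rt)$ squares of side $r$, and the integral of $|F|$ over them is at most
\begin{equation}\label{leak}
CLr/t .
\end{equation}

\emph{A thin nodal domain.} The nonconstant function $w$ solves a linear elliptic equation with smooth coefficients, and it vanishes at the origin together with its gradient. By the Hartman--Wintner theorem \cite{HW}, its leading term there is, after a linear change of variables, a homogeneous harmonic polynomial of degree at least two. So at least four sectors of alternating sign meet at the origin. By the minimum principle, two positive sectors belong to different components of $\{w>0\}\cap\Pi$. One of these components misses the right side of $\Pi$, and therefore lies in $T$. By the maximum principle it reaches the top or bottom side, say the top.

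Take a path in this component from a point near the origin to the top side. Choose a regular value $\alpha>0$ of $w$ below the values on the path. Let $Y\subset T$ be the component of $\{w>\alpha\}\cap\Pi$ containing the path. Let $0\le\chi(x_2)\le1$ be supported in $(L/4,L)$ and equal to $1$ on $[L/2,3L/4]$, with $|\chi'|\le C/L$. On the support of $\chi$, the boundary of $Y$ consists of level curves of $w$, so the normal flux $F\cdot\nu$ has constant sign there. The divergence theorem and \eqref{leak} give
\[
\int_{\partial Y}\chi\,|F\cdot\nu|=\Bigl|\int_Y\chi'F_2\Bigr|\le Cr/t .
\]

Let $E$ be the component of $(\Pi\cap\{x_2>L/4\})\setminus\overline Y$ which contains the right side. It contains all points of this strip to the right of $T$ and none to the left. Its boundary inside the strip is part of $\partial Y$. Put $\psi=\min(1,\max(0,w/H))$. Then $\psi-\mathbf 1_E$ vanishes outside $T$ in the strip, and the divergence theorem for $\chi(\psi-\mathbf 1_E)F$ yields
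\begin{equation}\label{small}
\int_\Pi\chi\,F\cdot\nabla\psi\le Cr/t .
\end{equation}

On the other hand, each horizontal line in $\Pi$ contains a point $x$ with $w(x)=H/2$. By \eqref{rise}, $0<w<H$ on the segment from $x$ to $x+re_1$. The integral of $\partial_1w$ over the part of this segment where $\partial_1w\ge t$ is at least $tr/2$. By \eqref{coercive}, the left side of \eqref{small} is at least $L\omega(t)/160$. Thus $r\ge t^2\omega(t)R/C$, which contradicts the hypothesis if $\gamma$ is small enough. This proves (ii).

\end{document}
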